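\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}

\title[Selection by the small mass limit]{Stochastic wave equation with degenerate H\"older noise coefficient: selection by the small mass limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the small mass limit of the damped stochastic wave equation
$$\mu\partial_t^2u=\partial_x^2u-\partial_tu+|u|^\gamma\dot W$$
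on the line, for every $\gamma\in(0,1)$, where $\dot W$ is space-time white noise. For $\gamma<\frac34$ the limiting heat equation is not unique in law, by a theorem of Mueller, Mytnik and Perkins. We prove that it has exactly one solution, in law, that spends no time at zero (uniformly in space). We then prove that arbitrary weak solutions of the wave equation with nonzero initial data converge to this solution as $\mu\to0$. The selected solution does not preserve positivity. In particular, for $\gamma=\frac12$ the small mass limit is not super-Brownian motion. The exponent $\frac34$ is sharp. The proof combines a Fourier duality with an exploding jump process and a multiscale lower bound on quadratic variation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the damped stochastic wave equation
\begin{equation}\label{wave}
\begin{aligned}
&\mu\,\partial_t^2u_\mu=\partial_x^2u_\mu-\partial_tu_\mu+|u_\mu|^\gamma\dot W,\qquad t>0,\ x\in\R,\\
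&u_\mu(0,\cdot)=u_0,\qquad \partial_tu_\mu(0,\cdot)=v_0,
\end{aligned}
\end{equation}
with mass $\mu\in(0,1]$, exponent $\gamma\in(0,1)$ and space-time white noise $\dot W$. Throughout, $u_0$ and $v_0$ are deterministic, bounded and Lipschitz. Setting $\mu=0$ gives the stochastic heat equation
\begin{equation}\label{heat}
\partial_tu=\partial_x^2u+|u|^\gamma\dot W,\qquad u(0,\cdot)=u_0 .
\end{equation}

The Smoluchowski--Kramers approximation asserts that solutions of a damped wave equation converge to the solution of the heat equation as $\mu\to0$. It is classical for Lipschitz noise coefficients. Han \cite{Han23} proved it, on an interval, for coefficients that are H\"older continuous of order above $\frac34$ and bounded away from zero. In these results the limit is identified because the heat equation has only one solution.

If both of Han's assumptions are dropped, this is no longer so. For $\gamma<\frac34$, equation \eqref{heat} has nonzero solutions starting from zero \cite{MMP}. Two questions arise. Does \eqref{heat} have a canonical real-valued solution? Does the small mass limit exist, and which solution is it? We answer both.

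Let $G_\mu$ be the fundamental solution of $\mathcal L_\mu=\mu\partial_t^2+\partial_t-\partial_x^2$, extended by zero to $t\le0$. Let $w_\mu$ solve $\mathcal L_\mu w_\mu=0$ with the given initial data. We write $z=(t,x)$ for a space-time point.

\begin{definition}\label{def:sol}
Let $\mu\ge0$ and let $g:\R\to[0,\infty)$ be continuous. A \emph{weak mild solution with mass $\mu$ and variance $g$} is a continuous adapted random field $u$, on a filtered probability space carrying a white noise $W$, such that $\sup_{t\le T,\,x}\E u(t,x)^2<\infty$ for every $T$ and
\begin{equation}\label{mild}
u(z)=w_\mu(z)+\int_{\R_+\times\R}G_\mu(z-z')\sqrt{g(u(z'))}\,W(dz')\qquad\text{a.s., for each }z.
\end{equation}
Solutions of \eqref{wave} and \eqref{heat} correspond to $g(v)=|v|^{2\gamma}$. A solution of \eqref{heat} is \emph{non-sticky} if
\begin{equation}\label{NS}
\lim_{\delta\downarrow0}\ \sup_{x\in\R}\int_0^T\P(|u(t,x)|\le\delta)\,dt=0\qquad\text{for every }T>0 .
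\end{equation}
\end{definition}

Convergence in law refers to $C(\R_+\times\R)$ with locally uniform convergence. We set
$$\alpha=2\gamma,\qquad H=\frac1{4(1-\gamma)}.$$
Our first theorem restores well-posedness to the heat equation.

\begin{theorem}\label{thm1}
\begin{enumerate}
\item For every $\gamma\in(0,1)$, any two non-sticky solutions of \eqref{heat} with the same initial value have the same law.
\item If $\gamma<\frac34$, a non-sticky solution $\bar u$ exists. There is $c=c(\gamma)>0$ such that, for all $t>0$ and $x\in\R$,
\begin{equation}\label{size}
\P(\bar u(t,x)=0)=0,\qquad \P(|\bar u(t,x)|\ge ct^H)\ge c .
\end{equation}
\item If $\gamma<\frac34$, any solutions of the heat equation with initial value $u_0$ and variance $|v|^{2\gamma}+\frac1n$ converge in law to $\bar u$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

Our second theorem says that inertia selects the same solution, with no noise added.

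\begin{theorem}\label{thm2}
Let $\gamma\in(0,1)$, and suppose that $u_0$ and $v_0$ are not both identically zero. For each $\mu\in(0,1]$ let $u_\mu$ be any weak mild solution of \eqref{wave}. Then $u_\mu$ converges in law as $\mu\to0$.
\begin{enumerate}
\item If $\gamma<\frac34$, the limit is the non-sticky solution $\bar u$ of \eqref{heat}.
\item If $\gamma\ge\frac34$, the limit is the pathwise unique solution of \eqref{heat}.
\end{enumerate}
\end{theorem}

Solutions of \eqref{wave} exist by Section \ref{sec:approx}, and we do not need them to be unique. The substance of Theorem \ref{thm2} is part (1). Part (2) follows from compactness and the uniqueness theorems of \cite{MP,LXY}.

\begin{remark}[Loss of positivity]
Let $u_0\ge0$ be nonzero and compactly supported. Then \eqref{heat} has a nonnegative solution \cite{Shiga}, and for $\gamma\ge\frac34$ this is the small mass limit. For $\gamma<\frac34$ it is not. Indeed $\E\bar u=w_0$, so by \eqref{size} the negative part of $\bar u$ satisfies
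$$2\,\E\,\bar u(t,x)^-\ge c^2t^H-w_0(t,x),$$
which is positive for every $t>0$ once $|x|$ is large. For $\gamma=\frac12$, this means that the wave equation with noise $\sqrt{|u|}\,\dot W$ does not approximate super-Brownian motion.
\end{remark}

\begin{remark}[Sharpness of $\frac34$]
Let $u_0=0$ and $v_0\not\equiv0$. For $\gamma\ge\frac34$ the limit is zero, and there is no non-sticky solution. For $\gamma<\frac34$ the limit is nonzero almost everywhere, and its law does not depend on $v_0$. By Theorem \ref{thm1}(1) it is symmetric, stationary in $x$, and self-similar: $\lambda^{-H}\bar u(\lambda t,\sqrt\lambda x)$ has the law of $\bar u$. The case $u_0=v_0=0$ must be excluded from Theorem \ref{thm2}, since then $u_\mu=0$ is a solution.
\end{remark}

\subsection{Related literature}

\subsubsection{Works on H\"older noise coefficients}
For the heat equation on the line, pathwise uniqueness holds for $\gamma$-H\"older coefficients when $\gamma>\frac34$ by Mytnik and Perkins \cite{MP}, and when $\gamma=\frac34$ by Li, Xiong and Yang \cite{LXY}. Below $\frac34$, uniqueness in law fails for \eqref{heat} \cite{MMP}. Han \cite{Han26} recently proved uniqueness in law at every H\"older exponent for bounded non-degenerate coefficients on the torus. For $|u|^\gamma$, uniqueness in law among \emph{nonnegative} solutions is classical when $\gamma=\frac12$. It is due to Mytnik \cite{Myt} when $\frac12<\gamma<1$, and is proved for all $\gamma\in(0,1]$ in \cite{nonneg}. None of these results covers $\bar u$.

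Theorem \ref{thm1} is an SPDE counterpart of the Engelbert--Schmidt theory \cite{ES}. There, Girsanov's equation $dX=|X|^\gamma dB$ with $\gamma<\frac12$ has many solutions, and exactly one law spends no time at zero. That theory rests on a time change, which is not available here. Theorem \ref{thm1}(2) also gives a proof of nonuniqueness for \eqref{heat}, in the class of Definition \ref{def:sol}, that does not use \cite{MMP}.

\subsubsection{Works on the wave equation and its small mass limit}
The approximation for SPDEs was established by Cerrai and Freidlin \cite{CF1,CF2} and extended by Salins \cite{Salins}. H\"older noise coefficients are treated in \cite{Han23}, and distributional drifts in \cite{irregular}. The second order ordinary equation with coefficient $|x|^\gamma$ is studied in \cite{Gomez}. The transport of roughness along characteristics, which we use in Section \ref{sec:SK}, goes back to \cite{Walsh,CN}. We know of no earlier small mass limit for an SPDE whose limiting equation is not unique in law.

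\subsection{Plan of this paper}
The function $|v|^\alpha$ is the exponent of a symmetric stable law. As a result, characteristic functions of solutions are dual to a jump process. The dual may explode, and the error in the duality formula is controlled by the probability that $u$ vanishes at the explosion point. Non-sticky solutions have no error, so they are unique. This adapts the approximate duality of Mytnik \cite{Myt}, who used Laplace transforms for nonnegative solutions. An explosion defect in such a Laplace duality is also noted in \cite{Huber}. Our argument uses the exact form of the coefficient.

The main task is to show that the dual does explode when $\gamma<\frac34$, uniformly in $\mu$. At times of order $\mu$ we use a Lyapunov function in light-cone coordinates. An induction on scales then carries the estimate to times of order one. The induction rests on a count similar to the cluster count of \cite{MMP}. A parabolic block contains about $L^3$ blocks that are $L$ times smaller. A fluctuation in one of them grows to the larger scale with probability about $L^{-(1+2H)}$. Finally, $1+2H<3$ exactly when $\gamma<\frac34$.

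Section \ref{sec:prelim} contains the basic estimates and the duality. Section \ref{sec:key} proves the mass-independent explosion estimate. Theorem \ref{thm1} is proved in Section \ref{sec:WP} and Theorem \ref{thm2} in Section \ref{sec:SK}.

\section{Stochastic estimates and duality}\label{sec:prelim}

\subsection{Kernel estimates and compactness}
The kernel $G_0$ is the heat kernel. For $\mu>0$ we have $G_\mu(t,x)=\mu^{-1/2}G_1(t/\mu,x/\sqrt\mu)$, where
\begin{equation}\label{kernel}
G_1(t,x)=\tfrac12e^{-t/2}I_0\big(\tfrac12\sqrt{t^2-x^2}\big)\one_{|x|<t},\qquad \int G_1(t,x)\,dx=1-e^{-t},
\end{equation}
and $I_0$ is the modified Bessel function. Since $I_0(r)\sim e^r/\sqrt{2\pi r}$ and $\sqrt{t^2-x^2}\le t-x^2/(2t)$,
\begin{equation}\label{gauss}
0\le G_\mu(t,x)\le Ct^{-1/2}e^{-x^2/(8t)},\qquad G_\mu\to G_0\ \text{ pointwise as }\mu\to0 .
\end{equation}
The space-time Fourier transform is $\widehat G_\mu(\omega,k)=(k^2-\mu\omega^2+i\omega)^{-1}$. It satisfies $\int|\widehat G_\mu|^2d\omega=\pi k^{-2}$ and $|\widehat G_\mu|\le|\omega|^{-1}$. By Plancherel's theorem, uniformly in $\mu$,
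\begin{equation}\label{incr}
\int|G_\mu(z+h)-G_\mu(z)|^2dz\le C\int\min(k^{-2},|h_1|+h_2^2)\,dk\le C(|h_1|^{1/2}+|h_2|).
\end{equation}

The free term is $w_\mu=(\mu\partial_tG_\mu+G_\mu)*u_0+\mu G_\mu*v_0$, with convolution in space. The first kernel is a probability measure, the law of the telegraph process \cite{Kac}. Hence $w_\mu$ is bounded and Lipschitz in $x$, uniformly in $t$ and $\mu\le1$. For $u_0\in C_b^2$ the first term equals $u_0+\int_0^tG_\mu(s)*u_0''\,ds$. By \eqref{gauss} and uniform approximation of $u_0$, it follows that $w_\mu\to w_0$ uniformly on $[0,T]\times\R$.

\begin{proposition}\label{compact}
Let $\mu_n\in[0,1]$ be constant or tend to $0$, with limit $\mu$. Let $g_n\to g$ uniformly, with $g_n(v)\le C(1+|v|^\alpha)$. Let $u_n$ be solutions with mass $\mu_n$, variance $g_n$ and fixed initial data. For $q\ge2$ and $T>0$,
$$\sup_n\sup_{t\le T,\,x}\E|u_n(t,x)|^q<\infty,$$
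and on $[0,T]\times\R$ the increments of $u_n-w_{\mu_n}$ have $L^q$ norm at most $C(|h_1|^{1/4}+|h_2|^{1/2})$. The sequence $u_n$ is tight, and each limit point is a solution with mass $\mu$ and variance $g$.
\end{proposition}

\begin{proof}
Put $N_q=\sup_{t\le T,x}\|u_n(t,x)\|_{L^q}$. The Burkholder and Minkowski inequalities and \eqref{gauss} give $N_q\le C(1+N_{q\gamma}^\gamma)$, with $C$ independent of $n$. Starting from $N_2<\infty$, all $N_q$ are finite. They are then uniformly bounded, because $N_{q\gamma}\le N_q$ and $\gamma<1$. The increment bound follows from \eqref{incr}, and tightness from Kolmogorov's criterion.

The identification of the limit is standard; compare \cite{Shiga}. Along a subsequence, realize $(u_n,W_n)\to(u,W)$ almost surely, viewing the noises as Brownian sheets. Independence of future increments passes to the limit, so $W$ is a white noise in the filtration of $(u,W)$. The integrands in \eqref{mild} converge in $L^2(\P\otimes dz')$ by \eqref{gauss} and the moment bounds. Approximation by Riemann sums shows that the stochastic integrals converge in probability.
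\end{proof}

\subsection{Lipschitz approximation of the coefficient}\label{sec:approx}
Let $\nu(d\xi)=c_\alpha|\xi|^{-1-\alpha}d\xi$ be normalized so that
$$a(v):=|v|^\alpha=\int(1-\cos\xi v)\,\nu(d\xi).$$
For $0\le\epsilon<R$ define
$$\kappa_R=\nu(|\xi|>R),\qquad b_{\epsilon,R}(v)=\kappa_R+\int_{\epsilon<|\xi|\le R}(1-\cos\xi v)\,\nu(d\xi),\qquad b_R=b_{0,R}.$$
Let $\chi(v)=\alpha\int_1^\infty\xi^{-1-\alpha}\cos(\xi v)\,d\xi$. Then $|\chi|\le1$, $\chi$ vanishes at infinity, and
\begin{equation}\label{bR}
b_R(v)-a(v)=\kappa_R\chi(Rv),\qquad b_R\ge\tfrac12a,\qquad |b_R(v)-b_{\epsilon,R}(v)|\le C\epsilon^{2-\alpha}v^2 .
\end{equation}
Since $b_R$ is positive and $b_R''$ is bounded, $\sqrt{b_R}$ is Lipschitz. The equation with variance $b_R$ therefore has a unique solution, given by Picard iteration. Letting $R\to\infty$ in Proposition \ref{compact} produces solutions with variance $a$. The same argument applies to $a+\frac1n$.

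Let $V_R^\mu$ be the solution with mass $\mu$, variance $b_R$ and \emph{zero} initial data. It is stationary in $x$. Put
$$\varphi_R^\mu(\tau,\xi)=\E\exp\big(i\xi V_R^\mu(\tau,0)\big).$$
The map $u\mapsto\lambda^{-H}u(\lambda t,\sqrt\lambda x)$ changes the mass $\mu$ to $\mu/\lambda$. It preserves the variance $a$ and changes $b_R$ to $b_{\lambda^HR}$. In particular,
\begin{equation}\label{scaling}
\varphi_R^\mu(\tau,\xi)=\varphi_{\tau^HR}^{\mu/\tau}(1,\tau^H\xi).
\end{equation}

\subsection{The dual process}
Fix $\mu\ge0$ and $0<\epsilon<R\wedge1$. For a finite sum $\eta=\sum_j\xi_j\delta_{z_j}$, write
$$\langle u,\eta\rangle=\sum_j\xi_ju(z_j),\qquad Y^\eta(z)=\sum_j\xi_jG_\mu(z_j-z).$$
Only atoms later than $z$ contribute to $Y^\eta(z)$.

On a separate probability space, with law $\mathbf P$ and expectation $\mathbf E$, take a Poisson process of points $(z,\xi,r)\in\R^2\times\R\times\R_+$ with intensity $\frac12dz\,\nu(d\xi)\,dr$. The dual process $\eta_s$ starts from $\eta$ at the time $T$ of its latest atom and runs \emph{backward} in time. For $z=(s,y)$, let $Y(z)=Y^{\eta_s}(z)$. A Poisson point is \emph{accepted} if $r\le Y(z)^2$. An accepted point acts as follows:
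\begin{itemize}
\item if $|\xi|\le\epsilon$, it has no effect;
\item if $\epsilon<|\xi|\le R$, the atom $\xi\delta_z$ is added to the state;
\item if $|\xi|>R$, the process is killed at $z$, and we set $Y=0$ from then on.
\end{itemize}
The rates are integrable between jumps by \eqref{gauss}. Each accepted point with $|\xi|>\epsilon$ kills with probability $\kappa_R/\kappa_\epsilon$. The number of jumps therefore has finite mean, and the process is well defined. The law of the killing point is the sub-probability measure
\begin{equation}\label{K}
K(dz)=\tfrac12\kappa_R\,\mathbf E[Y(z)^2]\,dz .
\end{equation}
Translating $\eta$ translates $K$.

\begin{lemma}\label{duality}
Let $u$ be a solution with mass $\mu$ and variance $g\le C(1+a)$. Let $s_0\ge0$ and $\Gamma\in\F_{s_0}$, and suppose that all atoms of $\eta$ are later than $s_0$. For $s\ge s_0$ define
$$F_s(\eta)=\E\big[\one_\Gamma\exp\big(i\,\E[\langle u,\eta\rangle\mid\F_s]\big)\big].$$
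Then
$$\Big|\E\big[\one_\Gamma e^{i\langle u,\eta\rangle}\big]-\mathbf E\big[F_{s_0}(\eta_{s_0});\ \text{alive at }s_0\big]\Big|\le\frac1{\kappa_R}\int_{\{s>s_0\}}\E\big|(g-b_{\epsilon,R})(u(z))\big|\,K(dz).$$
\end{lemma}

\begin{proof}
For fixed $\eta$, the martingale $M_s=\E[\langle u,\eta\rangle\mid\F_s]$ satisfies $d\langle M\rangle_s=\int Y^\eta(s,y)^2g(u(s,y))\,dy\,ds$. By It\^o's formula, $s\mapsto F_s(\eta)$ is absolutely continuous and
$$-\partial_sF_s(\eta)=\tfrac12\int Y^\eta(s,y)^2\,\E\big[\one_\Gamma e^{iM_s}g(u(s,y))\big]dy.$$
Since $u(s,y)$ is $\F_s$-measurable, $F_s(\eta+\xi\delta_{(s,y)})=\E[\one_\Gamma e^{iM_s+i\xi u(s,y)}]$. Give $F_s$ the value $0$ at the killed state. The generator of the dual, applied to $F_s$, is then
$$-\tfrac12\int Y^\eta(s,y)^2\,\E\big[\one_\Gamma e^{iM_s}b_{\epsilon,R}(u(s,y))\big]dy.$$
Add these two expressions and apply Dynkin's formula from $T$ down to $s_0$. All terms are integrable, because $|F_s|\le1$ and $\mathbf E\int Y^2\le2/\kappa_R$. The claim follows from \eqref{K} and $F_T(\eta)=\E[\one_\Gamma e^{i\langle u,\eta\rangle}]$.
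\end{proof}

We record the two cases that we need. Let $\pi^\mu_{\epsilon,R}(\tau,\xi)$ be the probability that the dual started from one atom of weight $\xi$ survives for time $\tau$. It is nonincreasing in $\tau$. For $g=b_R$, the error in Lemma \ref{duality} tends to zero with $\epsilon$, by \eqref{bR}. Therefore
\begin{equation}\label{survival}
\varphi_R^\mu(\tau,\xi)=\lim_{\epsilon\to0}\pi^\mu_{\epsilon,R}(\tau,\xi),\qquad \E\big[\cos(\xi V_R^\mu(t,x))\mid\F_s\big]\le\varphi_R^\mu(t-s,\xi).
\end{equation}
For $g=a$, the error is at most
\begin{equation}\label{defect}
\frac{C\epsilon^{2-\alpha}}{\kappa_R}+\int_{\{s>s_0\}}e_R(z)\,K(dz),\qquad e_R(z):=\E|\chi(Ru(z))| .
\end{equation}
Note that $e_R(z)\to\P(u(z)=0)$ as $R\to\infty$.

\section{Mass-independent estimates}\label{sec:key}

This section proves the following bound.

\begin{proposition}\label{key}
Let $\gamma<\frac34$. There are $p,\xi_*,\mu_0>0$, depending only on $\gamma$, such that
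$$\varphi_R^\mu(\tau,\xi_*\tau^{-H})\le1-p\qquad\text{whenever }\tau>0,\quad0\le\mu\le\mu_0\tau,\quad R\ge\tau^{-H}.$$
\end{proposition}

By \eqref{scaling} we may take $\tau=1$. We may also take $\mu>0$, since $V_R^\mu\to V_R^0$ in law by Proposition \ref{compact}.

\subsection{The case $\gamma<\frac12$}
Here we use the transience of the stable process of index $\alpha<1$. Choose $\zeta\in C_c^\infty((0,2)\times\R)$ with $0\le\zeta\le1$ and $\zeta(1,0)=1$, and set $\phi=\zeta^4$. Then $|\mathcal L_\mu\phi|\le C\zeta^2\le C\phi^{\alpha/2}$ for all $\mu\le1$.

Start the dual from $\xi_0\delta_{(1,0)}$, with $\xi_0>0$, and put $A=\frac12\int Y^2\phi^\alpha dz$. Recall that $\phi(z')=\int G_\mu(z'-z)\mathcal L_\mu\phi(z)\,dz$. If the dual is alive at time $0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{massbound}
|\langle\phi,\eta_0\rangle|=\Big|\int Y\mathcal L_\mu\phi\,dz\Big|\le C\sqrt A .
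\end{equation}

Consider the running sum of $\xi\phi(z)$ over all accepted points, of every size. Its jump measure has compensator $\nu(d\xi)\cdot\frac12Y^2\phi^\alpha dz$. By the time change theorem for stable integrals \cite{Kal}, on an extended space this sum is a symmetric stable process $S$ with L\'evy measure $\nu$, run with the clock $\frac12\int Y^2\phi^\alpha$. On survival we thus have
$$\xi_0+S_A=\langle\phi,\eta_0\rangle+\Delta,$$
where $\Delta$ is the contribution of the points with $|\xi|\le\epsilon$. By \eqref{K}, $\mathbf E|\Delta|\le C\epsilon^{1-\alpha}/\kappa_R$. Letting $\epsilon\to0$ and using \eqref{survival} and \eqref{massbound},
\begin{equation}\label{hit}
\varphi_R^\mu(1,\xi_0)\le\mathbf P\big(|\xi_0+S_r|\le1+C\sqrt r\ \text{ for some }r\ge0\big).
\end{equation}

The Green function of $S$ is a multiple of $|x|^{\alpha-1}$, so $|\xi_0+S_r|^{\alpha-1}$ is a nonnegative supermartingale. Its mean is at most $\xi_0^{\alpha-1}$. Its mean is also at most $Cr^{(\alpha-1)/\alpha}$, since $S_1$ has a bounded density. Apply the maximal inequality on $[0,1]$ and on each interval $[2^k,2^{k+1}]$. This bounds \eqref{hit} by
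$$C\xi_0^{\alpha-1}+C\sum_{k\ge0}\Big(\frac{2^{k/2}}{\max(\xi_0,2^{k/\alpha})}\Big)^{1-\alpha},$$
which tends to $0$ as $\xi_0\to\infty$. Proposition \ref{key} follows for $\gamma<\frac12$.

\subsection{Explosion of the dual at unit mass}
For $\gamma\ge\frac12$ the stable process is recurrent, and one linear functional of $Y$ is not enough. We first treat $\mu=1$, using a weighted $L^2$ norm along characteristics.

\begin{lemma}\label{explosion}
Let $\gamma\in(0,1)$. There are $C,\theta>0$ such that $\varphi_R^1(1,\xi_0)\le C|\xi_0|^{-2\theta}$ for all $R>0$ and $\xi_0\ne0$.
\end{lemma}

\begin{proof}
\emph{Step 1: light-cone coordinates.} Start the dual from $\xi_0\delta_{(1,0)}$. Write $\rho=1-s+y$ and $\omega=1-s-y$, so that $dz=\frac12d\rho\,d\omega$. The square $Q=\{0<\rho,\omega<1\}$ lies in $\{s>0\}$. By \eqref{kernel}, an atom of weight $\xi$ at $(\rho',\omega')$ contributes
$$\tfrac12\xi\,e^{-(\rho-\rho'+\omega-\omega')/4}\,I_0\big(\tfrac12\sqrt{(\rho-\rho')(\omega-\omega')}\big)\one_{\rho>\rho',\ \omega>\omega'}$$
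to $Y(\rho,\omega)$. No points are accepted outside $\{\rho,\omega>0\}$. So the acceptance of a point in $Q$ depends only on accepted points of $Q$ with both coordinates smaller.

Explore the Poisson points of $Q$ in order of increasing $\rho$, with the same rules. If the original dual survives for time $1$, the two explorations accept the same points of $Q$, by induction over the finitely many jumps. It is therefore enough to bound the survival probability of the new exploration.

Regard $Y=Y(\rho,\cdot)$ as a function on $(0,1)$. The series of $I_0$ shows that, between jumps,
\begin{equation}\label{drift}
\partial_\rho Y(\omega)=-\tfrac14Y(\omega)+\tfrac1{16}\int_0^\omega e^{-(\omega-\omega')/4}Y(\omega')\,d\omega'.
\end{equation}
Points are accepted at rate $\frac14Y(\omega')^2d\omega'\,\nu(d\xi)$. A jump replaces $Y$ by $Y+\xi h_{\omega'}$, where $h_{\omega'}(\omega)=\frac12e^{-(\omega-\omega')/4}\one_{\omega>\omega'}$.

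\emph{Step 2: the norm.} Define the decreasing function $\Lambda:[0,1]\to[0,1]$ and a Hilbert norm by
$$\Lambda(\omega)^{1-\gamma}=\tfrac12\big(1-e^{-(1-\gamma)(1-\omega)/2}\big),\qquad\|f\|^2=\int_0^1f^2\Lambda^\gamma d\omega .$$
We have $\Lambda'=\frac12\Lambda-\frac14\Lambda^\gamma$ and $\Lambda(1)=0$, which gives $\|h_{\omega'}\|^2=\Lambda(\omega')$. Put
$$Z=\|Y\|^2,\qquad U(\omega')=Z^{-1}\int_{\omega'}^1Y^2\Lambda^\gamma d\omega .$$
The weight is decreasing, so \eqref{drift} gives $|\partial_\rho Z|\le CZ$ between jumps. At a jump,
$$\|Y+\xi h_{\omega'}\|^2=Z(1+2\varsigma\tilde\xi+\tilde\xi^2),\qquad\tilde\xi=\xi\sqrt{\Lambda(\omega')/Z},$$
where $\varsigma$ is the cosine of the angle between $Y$ and $h_{\omega'}$. Since $h_{\omega'}$ is supported in $[\omega',1]$, we have $\varsigma^2\le U(\omega')$.

\emph{Step 3: a sign.} For $0<\theta\le\frac14$ and $U\in[0,1]$, set
$$J_\theta(U)=\int\Big[\tfrac12\sum_\pm\big(1\pm2\sqrt U\xi+\xi^2\big)^{-\theta}-1\Big]\nu(d\xi).$$
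By convexity, $J_\theta$ is nondecreasing in $U$. The bracket is $O(\theta\xi^2)$ for $|\xi|\le\frac14$. For other $\xi$ we use $|x^{-\theta}-1|\le\theta|\log x|\max(1,x^{-1/4})$ with $(1-|\xi|)^2\le x\le(1+|\xi|)^2$. Dominated convergence then gives
$$\lim_{\theta\to0}\frac1\theta\int_0^1J_\theta(U)\,dU=-\int\nu(d\xi)\int_0^1\tfrac12\log\big(1+\xi^4+2\xi^2(1-2U)\big)\,dU.$$
The inner integral is the average of $\log|x|$ over a sphere in $\R^3$ of radius $\xi^2$ centred at a unit vector. It is positive, because $\Delta\log|x|=|x|^{-2}$ in $\R^3$. We may therefore fix $\theta<1-\gamma$ with $\int_0^1J_\theta<0$.

\emph{Step 4: the Lyapunov function.} Apply the generator to $Z^{-\theta}$, with value $0$ at the killed state. Suppose first that all sizes $\xi$ produced jumps. Changing variables from $\xi$ to $\tilde\xi$, their contribution would be at most
$$\tfrac14Z^{-\theta}\int_0^1Y(\omega')^2\Big(\frac{\Lambda(\omega')}Z\Big)^\gamma J_\theta(U(\omega'))\,d\omega'=\tfrac14Z^{1-\gamma-\theta}\int_0^1J_\theta(U)\,dU .$$
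Replacing the jumps with $|\xi|>R$ by killing only lowers this. Removing the jumps with $|\xi|\le\epsilon$ changes it, for $Z\ge16$, by at most $CZ^{-\theta-1}\int Y^2\Lambda\le CZ^{-\theta}$. Including the drift, the generator is at most
$$Z^{-\theta}(C-cZ^{1-\gamma})\le-1\qquad\text{for }Z\ge Z_*,$$
where $Z_*$ does not depend on $\epsilon$ or $R$.

Let $\sigma$ be the first $\rho$ at which $Z\le Z_*$, or killing occurs, or $\rho=1$. Optional stopping and Fatou's lemma give
$$\mathbf E[Z_\sigma^{-\theta};\text{ alive}]+\mathbf E\sigma\le(\xi_0^2\Lambda(0))^{-\theta}.$$
On survival, either $\sigma=1$ or $Z_\sigma\le Z_*$. Hence $\pi^1_{\epsilon,R}(1,\xi_0)\le(1+Z_*^\theta)(\xi_0^2\Lambda(0))^{-\theta}$, and \eqref{survival} finishes the proof.
\end{proof}

\subsection{The case $\frac12\le\gamma<\frac34$: induction on scales}
Write $V=V_R^1$. No constant in this subsection depends on $R>0$. Put
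$$\beta=1+2H=\frac{3-\alpha}{2-\alpha}<3 .$$
Fix a multiple $L$ of $4$ with $L^{3-\beta}\ge128$. Let $\ell_0\ge5$ be a large constant, chosen below, and set $\ell_k=\ell_0L^k$ and $m_k=L^{\beta k}$. A \emph{$k$-block} is a cell of the grid on $\R_+\times\R$ with time step $\ell_k^2$ and space step $\ell_k$. For a block $B$, put
$$A_B=\int_Bb_R(V(z))\,dz .$$

\begin{lemma}\label{induction}
For a suitable $\ell_0$ there is $p_0>0$ such that, for every $k\ge0$ and every finite family $\mathcal S$ of distinct $k$-blocks,
\begin{equation}\label{Hk}
\E\exp\Big(-m_k^{-2}\sum_{B\in\mathcal S}A_B\Big)\le e^{-p_0|\mathcal S|}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the case $k=0$.} By Lemma \ref{explosion} and \eqref{survival}, there is $\xi_1$ such that
$$\E[1-\cos(\xi_1V(t,x))\mid\F_s]\ge\tfrac12\qquad\text{for }t\ge s+1 .$$
By \eqref{bR}, $1-\cos\xi_1v\le C(b_R(v)\wedge1)$. For a $0$-block $B$ with initial time $s$ and spatial centre $x_B$, let
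$$X_B=\int_{s+1}^{s+2}\int_{|x-x_B|\le1/2}\big(b_R(V)\wedge1\big)\,dx\,dt .$$
Then $0\le X_B\le A_B\wedge1$ and $\E[X_B\mid\F_s]\ge c$. Thus $\E[e^{-X_B}\mid\F_s]\le e^{-p_0}$ for some $p_0>0$.

The kernel $G_1$ propagates at speed one. By Picard iteration, $X_B$ is measurable with respect to $\F_s$ and the noise in $B$. The variables $X_B$ for blocks with the same initial time $s$ are therefore conditionally independent given $\F_s$. Conditioning one row of blocks at a time proves \eqref{Hk} for $k=0$. We decrease $p_0$ so that $p_0N\le1$, where $N=L^3/4$.

\emph{Step 2: a martingale with small terminal value.} Assume \eqref{Hk} at level $k$, and write $m=m_k$, $m'=m_{k+1}$ and $\ell=\ell_{k+1}$. Fix $\phi\in C_c^\infty((0,1)^2)$ with $0\le\phi\le1$ and $\phi=1$ on $[\frac14,\frac34]^2$. For a $(k+1)$-block $B$, let $\phi_B$ be the copy of $\phi$ rescaled to $B$. It equals $1$ on $N$ of the $k$-blocks in $B$, which we call the core of $B$. Define
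$$M_B(t)=\int_0^t\!\!\int\phi_B\sqrt{b_R(V)}\,dW .$$
These martingales are orthogonal for distinct $B$, and
\begin{equation}\label{QV}
\sum_{B'\text{ in the core of }B}A_{B'}\le\langle M_B\rangle_\infty\le A_B .
\end{equation}
By stochastic Fubini, $M_B(\infty)=\int V\mathcal L_1^*\phi_B\,dz$, where $|\mathcal L_1^*\phi_B|\le C\ell^{-2}$. Since $\alpha\ge1$ and $|B|=\ell^3$, Jensen's inequality and \eqref{bR} give
$$|M_B(\infty)|^\alpha\le C_0\ell^{\alpha-3}A_B,$$
with $C_0$ depending only on $\phi$ and $\alpha$.

Let $\psi$ be the convex function equal to $x^2/(2m)$ for $|x|\le m$ and to $|x|-m/2$ otherwise. Then $\psi(x)\le m^{1-\alpha}|x|^\alpha$. Since $\beta(2-\alpha)=3-\alpha$,
$$C_0m^{1-\alpha}m'\ell^{\alpha-3}=C_0L^{\beta+\alpha-3}\ell_0^{\alpha-3}.$$
We choose $\ell_0$ so that this is at most $1$. Then, for every $k$,
\begin{equation}\label{terminal}
\psi(M_B(\infty))\le A_B/m' .
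\end{equation}

\emph{Step 3: a pathwise inequality.} Write $M=M_B$ and $q_B=\langle M\rangle_\infty\wedge m^2$. Let $\sigma\le\infty$ be the first time at which $|M|=m$ or $\langle M\rangle=m^2$. By It\^o's formula,
$$q_B\le\langle M\rangle_\sigma+M_\sigma^2=2M_\sigma^2-2\int_0^\sigma M\,dM .$$
By convexity, $2M_\sigma^2=4m\psi(M_\sigma)\le4m\psi(M_\infty)-4M_\sigma(M_\infty-M_\sigma)$. Together with \eqref{terminal}, this gives
\begin{equation}\label{pathwise}
\frac{q_B}m\le\frac{4A_B}{m'}+\int_0^\infty\Theta_B\,dM_B .
\end{equation}
Here $\Theta_B=-2M/m$ up to time $\sigma$ and $\Theta_B=-4M_\sigma/m$ afterwards, so $|\Theta_B|\le4$.

\emph{Step 4: summing over blocks.} Let $\mathcal S$ be a finite family of $(k+1)$-blocks, and put $I=\frac1{8m'}\sum_{\mathcal S}\int\Theta_B\,dM_B$. Orthogonality and \eqref{QV} give $\langle I\rangle\le\frac1{4m'^2}\sum_{\mathcal S}A_B$. By \eqref{pathwise},
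$$-\frac1{m'^2}\sum_{\mathcal S}A_B\le I-\langle I\rangle-\frac1{8mm'}\sum_{\mathcal S}q_B .$$
Since $\E e^{2I-2\langle I\rangle}\le1$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{CS}
\E\exp\Big(-\frac1{m'^2}\sum_{\mathcal S}A_B\Big)\le\Big(\E\prod_{B\in\mathcal S}e^{-q_B/(4mm')}\Big)^{1/2}.
\end{equation}
Let $D_B$ be $m^{-2}$ times the left side of \eqref{QV}, and let $r=1/(8L^\beta)$. Then
$$e^{-q_B/(4mm')}\le e^{-2r(D_B\wedge1)}\le1-r(D_B\wedge1)\le1-r+re^{-D_B}.$$
Expand the product of the last expressions over $B\in\mathcal S$. Each term involves a union of cores, so \eqref{Hk} at level $k$ applies to it. The right side of \eqref{CS} is therefore at most
$$\big(1-r+re^{-p_0N}\big)^{|\mathcal S|/2}\le\exp\big(-\tfrac14rNp_0|\mathcal S|\big).$$
Finally, $\frac14rN=L^{3-\beta}/128\ge1$. This proves \eqref{Hk} at level $k+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $\frac12\le\gamma<\frac34$]
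Apply \eqref{Hk} to one block with initial time $0$. Jensen's inequality gives $\E A_B\ge p_0m_k^2$. By stationarity in $x$,
$$\int_0^{\ell_k^2}\E\,b_R(V(t,0))\,dt\ge p_0m_k^2/\ell_k .$$
By \eqref{kernel}, \eqref{gauss} and Cauchy--Schwarz, $\int G_1(t,x)^2dx\ge ct^{-1/2}$ for $t\ge1$. Given $\tau\ge2\ell_0^2$, choose $k$ with $2\ell_k^2\le\tau<2\ell_{k+1}^2$. It\^o's isometry gives
$$\E V(\tau,0)^2\ge c\tau^{-1/2}m_k^2/\ell_k\ge c\tau^{\beta-1}=c\tau^{2H}.$$
This holds for every $R>0$. Rescaling with $\lambda=\tau=1/\mu$, we obtain $\E V_R^\mu(1,0)^2\ge c$ for all $\mu\le\mu_0:=1/(2\ell_0^2)$. For $R\ge1$, the moment estimate in Proposition \ref{compact} gives $\E V_R^\mu(1,0)^4\le C$. Hence
$$\varphi_R^\mu(1,\xi)\le1-\tfrac12c\,\xi^2+\tfrac1{24}C\xi^4,$$
and a small fixed $\xi=\xi_*$ proves the claim.
\end{proof}

\section{Existence and uniqueness of non-sticky solutions}\label{sec:WP}

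\subsection{Proof of weak uniqueness}
We prove Theorem \ref{thm1}(1). Let $u^1,u^2$ be non-sticky solutions with the same initial value, and let $e_R^1,e_R^2$ be the corresponding functions in \eqref{defect}. Let $\eta$ have its atoms at times in $(0,T]$, and let $\eta^h$ be its translate by $h\ge0$ in time.

Apply Lemma \ref{duality} with $\mu=0$, $s_0=0$ and $\Gamma$ the whole space. The function $F_0(\eta')=e^{i\langle w_0,\eta'\rangle}$ is the same for both solutions. With $K$ the killing law for $\eta$, \eqref{defect} gives
$$\big|\E e^{i\langle u^1,\eta^h\rangle}-\E e^{i\langle u^2,\eta^h\rangle}\big|\le\frac{C\epsilon^{2-\alpha}}{\kappa_R}+\sum_{j=1,2}\int\one_{s+h>0}\,e_R^j(s+h,y)\,K(ds,dy).$$
Integrate over $h\in[0,1]$, use that $K$ has mass at most one, and let $\epsilon\to0$:
$$\int_0^1\big|\E e^{i\langle u^1,\eta^h\rangle}-\E e^{i\langle u^2,\eta^h\rangle}\big|\,dh\le\sum_{j=1,2}\sup_y\int_0^{T+1}e_R^j(s,y)\,ds .$$
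Now $e_R^j(z)\le\P(|u^j(z)|\le R^{-1/2})+\sup_{|v|\ge\sqrt R}|\chi(v)|$. By \eqref{NS}, the right side tends to $0$ as $R\to\infty$. The integrand on the left is continuous in $h$, so it vanishes at $h=0$. Thus $u^1$ and $u^2$ have the same finite-dimensional distributions. \qed

\subsection{A criterion for non-stickiness}
Let $\gamma<\frac34$, and take $p$ and $\xi_*$ from Proposition \ref{key}. Consider the inequality
\begin{equation}\label{criterion}
\E\Big[f(u(s,x))\cos\big(\xi_*(t-s)^{-H}u(t,x)\big)\Big]\le(1-p)\,\E f(u(s,x)),\qquad0\le f\in C_b(\R).
\end{equation}
For fixed $s,t,x$, it is preserved under convergence in law.

\begin{lemma}\label{nonsticky}
Let $u$ solve \eqref{heat} and satisfy \eqref{criterion} for all $x\in\R$ and $0<t/2<s<t$. Then $u$ is non-sticky and satisfies \eqref{size}.
\end{lemma}

\begin{proof}
Put $c_1=\sqrt p/\xi_*$. Since $1-\cos y\le\frac p2+2\cdot\one_{|y|>\sqrt p}$, inequality \eqref{criterion} implies
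\begin{equation}\label{escape}
\P\big(|u(t,x)|>c_1(t-s)^H\ \big|\ u(s,x)\big)\ge p/4 .
\end{equation}
Taking $s=2t/3$ gives the second claim in \eqref{size}.

Fix $T$ and let $Q(\tau,\delta)=\sup\{\P(|u(t,x)|\le\delta):\tau\le t\le T,\ x\in\R\}$. By Proposition \ref{compact} and the Lipschitz continuity of $u_0$, we have $\E|u(t,x)-u(t-r,x)|^2\le C\sqrt r$. Let $0<r<\tau/2$ and $\delta'\le\min(c_1r^H,\delta/2)$. Split the event $\{|u(t,x)|\le\delta'\}$ according to whether $|u(t-r,x)|\le\delta$. By \eqref{escape} and Chebyshev's inequality,
$$Q(\tau,\delta')\le(1-p/4)\,Q(\tau-r,\delta)+C\sqrt r\,\delta^{-2}.$$
Let $\delta'\to0$, then $r\to0$, then $\delta\to0$. For every $0<\tau'<\tau$ we obtain
$$Q(\tau,0+)\le(1-p/4)\,Q(\tau',0+).$$
This can be iterated arbitrarily often, so $Q(\tau,0+)=0$ for every $\tau\in(0,T]$. Both \eqref{NS} and the first claim in \eqref{size} follow.
\end{proof}

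\subsection{Proof of weak existence}
We prove parts (2) and (3) of Theorem \ref{thm1}. Let $u_n$ solve the heat equation with variance $a+\frac1n$. Kill the dual at the additional rate $\frac1{2n}Y(z)^2dz$. This can only lower its survival probability. The proof of Lemma \ref{duality} applies with $b_{\epsilon,R}+\frac1n$ and $\kappa_R+\frac1n$ in place of $b_{\epsilon,R}$ and $\kappa_R$. By \eqref{bR}, for $\Gamma\in\F_s$,
$$\E[\one_\Gamma\cos(\xi u_n(t,x))]\le\P(\Gamma)\,\pi^0_{\epsilon,R}(t-s,\xi)+n(\kappa_R+C\epsilon^{2-\alpha}).$$
Take $\xi=\xi_*(t-s)^{-H}$, let $\epsilon\to0$, and then let $R\to\infty$. By \eqref{survival} and Proposition \ref{key}, $u_n$ satisfies \eqref{criterion}.

By Proposition \ref{compact}, the sequence $u_n$ is tight and its limit points solve \eqref{heat}. By Lemma \ref{nonsticky}, they are non-sticky and satisfy \eqref{size}. By part (1), they all have the same law. \qed

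\section{The Smoluchowski--Kramers approximation}\label{sec:SK}

\subsection{The zero set at positive mass}
To remove the error \eqref{defect} for the wave equation, we show that none of its solutions can stay at zero once a disturbance has arrived.

Choose $x_0$ with $u_0(x_0)\ne0$ or, if $u_0\equiv0$, with $v_0(x_0)\ne0$. In both cases, for each $\mu>0$, we have $w_\mu(t,x_0)\ne0$ for all small $t>0$.

\begin{proposition}\label{zeroset}
Let $u$ be any solution of \eqref{wave} with $\mu>0$. Almost surely, $u\ne0$ almost everywhere in the cone $\mathcal C_\mu=\{(t,x):\sqrt\mu\,|x-x_0|<t\}$.
\end{proposition}

\begin{proof}
By scaling we may take $\mu=1$.

\emph{Step 1: spatial increments.} Fix $t>0$ and $x$. For small $h>0$, put
$$k_h(s,y)=\frac{G_1(t-s,x+h-y)-G_1(t-s,x-y)}{\sqrt h},\qquad D_h(s)=\int_0^s\!\!\int k_h|u|^\gamma dW .$$
By \eqref{kernel}, $k_h$ has bounded support in $\{s\ge0\}$. It is $O(\sqrt h)$ outside two strips of width $h$ along the characteristics $y=x\pm(t-s)$. On these strips $hk_h^2$ is bounded, and it equals $\frac14e^{-(t-s)}+O(h)$ when $t-s>h$. Thus $D_h(t)$ is bounded in every $L^q$. By continuity of $u$ and the moment bounds,
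$$\langle D_h\rangle_t\longrightarrow\mathcal Q(t,x):=\frac14\sum_\pm\int_0^te^{-(t-s)}\,|u(s,x\pm(t-s))|^\alpha ds\qquad\text{in }L^2 .$$

Next, $D_h(t)^2-\langle D_h\rangle_t=2\int D_h(s)k_h|u|^\gamma dW$. These integrands are bounded in $L^2(\P\otimes dz)$, and they tend to zero in norm outside strips of vanishing measure. They therefore tend to zero weakly. The stochastic integral is an isometry, so the integrals tend to zero weakly in $L^2(\P)$. Consequently
\begin{equation}\label{weak}
\E\big[D_h(t)^2\one_{u(t,x)=0}\big]\longrightarrow\E\big[\mathcal Q(t,x)\one_{u(t,x)=0}\big].
\end{equation}

\emph{Step 2: zeros force $\mathcal Q$ to vanish.} If $u(t,x)=u(t,x+h)=0$, then $|D_h(t)|\le C\sqrt h$, since $w_1$ is Lipschitz in $x$. The left side of \eqref{weak} is thus at most
$$Ch+C\,\P\big(u(t,x)=0,\ u(t,x+h)\ne0\big)^{1/2}.$$
The integral of this bound over any bounded interval of $x$ tends to $0$, by continuity of translations in $L^1_{\rm loc}$ applied to $\one_{u(t,\cdot)=0}$. By Fatou's lemma and Fubini's theorem, almost surely $\mathcal Q\,\one_{u=0}=0$ almost everywhere.

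Let $\mathcal N$ be the open set $\{t>0,\ u\ne0\}$. We have shown that almost every point with a backward characteristic meeting $\mathcal N$ belongs to $\mathcal N$.

\emph{Step 3: propagation.} Use the coordinates $(t+x,t-x)$, and let $I\times J\subset\mathcal N$ be an open rectangle. By Step 2, almost all of $(\inf I,\infty)\times J$ lies in $\mathcal N$. By Fubini's theorem and Step 2 again, so does almost all of $(\inf I,\infty)\times(\sup J,\infty)$. Shrinking the rectangle, we see that $\mathcal N$ contains almost all of the forward cone of each of its points.

It remains to find points of $\mathcal N$ arbitrarily close to $(0,x_0)$. Let $t>0$ be small and rational. On the event that $u$ vanishes throughout the closed backward cone of $(t,x_0)$, the stochastic integral in \eqref{mild} has zero quadratic variation. On this event $0=u(t,x_0)=w_1(t,x_0)$ almost surely. Since $w_1(t,x_0)\ne0$, the event is null. The proposition follows.
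\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
By Proposition \ref{compact}, $u_\mu$ is tight along every sequence $\mu\to0$, and every limit point solves \eqref{heat}.

Suppose that $\gamma<\frac34$. Fix $x$ and $0<t/2<s<t$, and put $\xi=\xi_*(t-s)^{-H}$. Take $\mu$ so small that
$$\mu\le\mu_0(t-s)\qquad\text{and}\qquad\sqrt\mu\,|x-x_0|+(t-s)<s .$$
For small $\delta>0$, consider the backward light cones of the points $(t,x)+h$ with $h\in[0,\delta]^2$. Their parts after time $s$ all lie in one compact set $D\subset\mathcal C_\mu$.

Let $K$ be the killing law of the dual started from $\xi\delta_{(t,x)}$. It is supported in the backward light cone of $(t,x)$. Apply Lemma \ref{duality} to $\xi\delta_{(t,x)+h}$, with $s_0=s$ and $\Gamma\in\F_s$. Using \eqref{defect} and the monotonicity of the survival probability,
$$\E\big[\one_\Gamma\cos\big(\xi u_\mu((t,x)+h)\big)\big]\le\P(\Gamma)\,\pi^\mu_{\epsilon,R}(t-s,\xi)+\frac{C\epsilon^{2-\alpha}}{\kappa_R}+\int(\one_De_R)(z+h)\,K(dz).$$
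Average over $h\in[0,\delta]^2$. The average of the last term is at most $\delta^{-2}\int_De_R$, which tends to $0$ as $R\to\infty$ by Proposition \ref{zeroset}. Let $\epsilon\to0$, then $R\to\infty$, then $\delta\to0$. By \eqref{survival}, Proposition \ref{key} and the continuity of $u_\mu$,
$$\E\big[\cos(\xi u_\mu(t,x))\mid\F_s\big]\le1-p .$$

Thus, for each fixed $s,t,x$, inequality \eqref{criterion} holds for $u_\mu$ once $\mu$ is small. Every limit point therefore satisfies \eqref{criterion} for all such $s,t,x$, and is non-sticky by Lemma \ref{nonsticky}. By Theorem \ref{thm1}(1), it has the law of $\bar u$. This proves part (1).

Suppose now that $\gamma\ge\frac34$. We use \cite[Theorem 1.2]{LXY}, which extends \cite{MP} to the endpoint. It states that the heat equation on $\R$, with a $\gamma$-H\"older noise coefficient of linear growth, has a pathwise unique strong solution with paths in $C(\R_+;C_{\rm tem})$. In particular, such solutions are unique in law. Here $C_{\rm tem}$ consists of the continuous $f$ with $\sup_xe^{-\lambda|x|}|f(x)|<\infty$ for all $\lambda>0$. The different normalization of the Laplacian is removed by rescaling $x$. The bounds in Proposition \ref{compact} are uniform in $x$, so Kolmogorov's criterion places every limit point in this path space. Hence all limit points have the same law, which proves part (2). \qed

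\end{document}
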